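\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lem}[theorem]{Lemma}
\newtheorem{ddd}[theorem]{Definition}
\newtheorem{kor}[theorem]{Corollary}
\newtheorem{que}[theorem]{Question}

\newcommand{\proof}{\noindent{\it Proof.}\quad}
\newcommand{\hB}{\hspace*{\fill}$\Box$\par\medskip}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\ch}{\mathbf{ch}}
\newcommand{\Sig}{\mathrm{Sig}}
\newcommand{\Diff}{\mathrm{Diff}}
\newcommand{\Symp}{\mathrm{Symp}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Tr}{\mathrm{Tr}}

\title{Secondary Invariants for Finite Group Actions\\ and the Jordan Property}
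\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We attach to a finite group action a secondary invariant built from
$\eta$-invariants, and we identify it with a sum over fixed point sets.
An estimate of its denominator shows that a non-zero characteristic number
forces every finite $p$-group to have a short orbit, with a bound involving
only this number and the dimension. It follows that the diffeomorphism group
of a closed connected oriented manifold is Jordan unless the manifold bounds
rationally. The symplectomorphism group is Jordan if a Chern number is
non-zero, but it is not Jordan for $T^4\times S^2$. This answers the
symplectic case of a question of Mundet i Riera.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Review of the results}

An index is an integer, but the local formula which computes it still makes
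sense on a manifold with boundary. Its failure to be integral there is a
secondary invariant, measured by $\eta$-invariants \cite{APS}. Bunke and
Naumann \cite{BN} apply this mechanism to the Witten genus. They evaluate the
resulting invariant by comparing a zero bordism with a rational zero bordism.
A similar comparison can be made for quotients by finite groups. We prove a
fixed point theorem for $p$-groups (Theorem \ref{orbit}), which we apply to
two questions about the Jordan property.

A group is called {\em Jordan} if there is a constant $C$ such that each of
its finite subgroups has an abelian subgroup of index at most $C$. The name
refers to Jordan's theorem that $GL_m(\R)$ has this property. Ghys conjectured
that $\Diff(X)$ is Jordan for every closed manifold $X$. This fails for
$T^2\times S^2$ \cite{CPS1}, and the following two questions remain, see
\cite{M1} and \cite[Section 2]{M5}.

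\begin{que}\label{q1}
For which closed manifolds $X$ is $\Diff(X)$ Jordan?
\end{que}

\begin{que}\label{q2}
Is the automorphism group of a closed symplectic (respectively complex, almost
complex, Lorentz) manifold always Jordan?
\end{que}

We write $p_I$ for a possibly empty monomial in the Pontrjagin classes.

\begin{theorem}\label{diff}
Let $X$ be a closed connected oriented smooth manifold. The group $\Diff(X)$
is Jordan in each of the following cases.
\begin{enumerate}
\item Some Pontrjagin number $\langle p_I,[X]\rangle$ is non-zero.
\item We have $\langle\alpha\cup p_I,[X]\rangle\ne0$ for some $I$ and some
$\alpha\in H^1(X;\Z)$.
\item We have $b_1(X)=0$ and
$\langle x_1\cup\dots\cup x_l\cup p_I,[X]\rangle\ne0$ for some $I$ and some
$x_1,\dots,x_l\in H^2(X;\Z)$.
\end{enumerate}
\end{theorem}

Case 3 shows that the full diffeomorphism group of a closed connected
symplectic manifold with $b_1=0$ is Jordan.

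\begin{theorem}\label{symp}
\begin{enumerate}
\item The automorphism group of a closed connected symplectic, complex or
almost complex manifold with a non-zero Chern number is Jordan.
\item For every $n\ge3$ the symplectomorphism group of $T^{2n-2}\times S^2$,
with the product of the standard form and a round area form, is not Jordan.
\end{enumerate}
\end{theorem}

Hence the symplectic case of Question \ref{q2} has a negative answer. The two
theorems also determine what bordism can say about these questions.

\begin{kor}\label{bord}
\begin{enumerate}
\item For $m\ge4$, a class in $\Omega^{SO}_m\otimes\Q$ is represented by a
connected manifold with non-Jordan diffeomorphism group if and only if it is
zero.
\item For $n\ge3$, a class in $\Omega^U_{2n}$ is represented by a connected
symplectic manifold with non-Jordan symplectomorphism group if and only if it
is zero.
\end{enumerate}
\end{kor}

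\subsection{Twisted signatures, short orbits, and $b^{geom}$}

Let $G$ be a finite group. A {\em $G$-manifold} is a compact oriented smooth
manifold of pure even dimension with a smooth orientation preserving action of
$G$. It need not be connected, and the action need not be effective. A
{\em $G$-bundle} is a formal difference of equivariant complex vector bundles.
For a $G$-bundle $E$ on a closed $G$-manifold $X$ of dimension $2n$ we put
$$\Sig(X,E):=\langle\cL(X)\cup\ch(E),[X]\rangle\ ,\qquad
\cL(X):=\prod_{i=1}^n\frac{x_i}{\tanh(x_i/2)}\ ,$$
where $\pm x_i$ are the Chern roots of $TX\otimes\C$. This is the index of the
signature operator twisted by $E$ \cite{AS}. In particular it is the dimension
of a virtual representation of $G$. We set
\begin{equation}\label{delta}
\delta_p(n):=\begin{cases}\lfloor n/(p-1)\rfloor& p\mbox{ odd}\\
2n+1&p=2\end{cases}\ ,\qquad
\kappa_n:=\prod_{p}p^{\binom{n+1}{2}\delta_p(n)}\ .
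\end{equation}
The product runs over all primes and has finitely many factors different
from $1$.

\begin{theorem}\label{orbit}
Let $E$ be a $G$-bundle on a closed $G$-manifold $X$ of dimension $2n$, and
assume that $d:=\Sig(X,E)\ne0$. Then the greatest common divisor of the orbit
lengths divides $\kappa_nd^{n+1}$. If $G$ is a $p$-group, then there is an
orbit whose length divides $\kappa_nd^{n+1}$.
\end{theorem}

The bound depends neither on $G$ nor on the topology of $X$. Let us indicate
where it comes from. Suppose that $X$ is connected and the action is
effective. We cut $X$ along an invariant hypersurface $M$ into a part $Z$ on
which $G$ acts freely and a part $W$ containing all points with non-trivial
stabilizer. The manifold $M/G$ then bounds in two ways. It bounds the manifold
$Z/G$, and it bounds the orbifold $W/G$, which serves as a rational zero
bordism. From $W$ and the $\eta$-invariant of $M/G$ we construct
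$b^{an}\in\R/\Z$, and we show that
\begin{equation}\label{three}
b^{geom}=b^{an}=b^{top}\ .
\end{equation}
Here $b^{geom}=[d/|G|]$ is obtained from $Z$, while $b^{top}$ is a sum over
the fixed point sets in $W$. If $G$ is large, then $b^{geom}$ has large order.
This forces one of the fixed point sets to carry a twisted signature which is
not much more divisible than $d$, and we can argue by induction on the
dimension.

The pattern (\ref{three}) resembles that of \cite{BN}, whose notation we follow. There the dependence on the
zero bordism is removed by means of a string structure and a quotient by
modular forms. We need neither, since we keep $W$ as part of the data. The
analysis behind (\ref{three}) is classical \cite{APS,Don}, and for closed $X$
the equality of its outer terms is the integrality of the orbifold index
\cite{Kaw}. The middle term gives a fixed point theorem for manifolds with
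boundary as well (Proposition \ref{bdry}). The example in Theorem
\ref{symp}.2 is a direct construction which does not use the invariant.

\subsection{Earlier work}

The group $\Diff(X)$ is known to be Jordan if $X$ has non-zero Euler
characteristic, is an integral homology sphere, is flat, maps with non-zero
degree to a torus, or has dimension at most three. We refer to
\cite{M1,M4} and the survey \cite{M5}. Four-manifolds with non-zero signature
are treated in \cite{MS}. In any dimension the case of the signature can be
read off from \cite{M4}, because a homologically trivial periodic map then has
a fixed point by the $G$-signature theorem. That argument uses the
cohomological meaning of the signature and does not apply to the other
Pontrjagin numbers. Symplectomorphism groups are known to be Jordan if $b_1=0$
\cite{M3} and in dimension four \cite{MS}. Thus our six-dimensional example
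has the smallest possible dimension.

The closest predecessor of Theorem \ref{orbit} is due to Mundet i Riera
\cite{M3}. He considers a complex vector bundle with non-zero Euler number and
$p$-groups which act on the bundle and preserve an almost complex structure on
the base. He finds an orbit whose length is bounded in terms of the manifold
and the bundle. We take from \cite{M3} the strategy of deriving the Jordan
property from short orbits of $p$-groups, and the lifting of actions to line
bundles. Theorem \ref{orbit} needs no almost complex structure, and its bound
is explicit and independent of the manifold. An application of \cite{M3} to
flag bundles should give a second route to Theorem \ref{diff}.1,
\ref{diff}.3 and \ref{symp}.1, though we have not found these statements in
the literature. The proof of Theorem \ref{diff}.2 uses hypersurfaces which
vary with the action, and it depends on the uniformity of our bound.

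For abelian $p$-groups, relations between orbit lengths and characteristic
numbers go back to \cite{CF,Bro}; algebraic versions are in \cite{H1,KZ}.
Non-abelian groups are studied by Haution \cite{H1,H2} for varieties with a
Chern number prime to $p$, and by Gettig \cite{Get} for indices modulo $p$ in
dimensions at most $2(p-1)$. The case $p>n+1$, $p\nmid d$ of Theorem
\ref{orbit} overlaps with these results. What is new is the bound for all
primes and dimensions and for arbitrary divisibility of $d$.

\subsection{Examples}

\begin{itemize}
\item The simply connected manifold
$(\CP^2\times\CP^2)\,\sharp\,\overline{\CP^4}\,\sharp\,6(S^3\times S^5)$ has
Euler characteristic and signature zero, and $p_2=9-10\ne0$. Its
diffeomorphism group is Jordan.
\item If $Y$ is connected with a non-zero Pontrjagin number, then
$\Diff(S^1\times Y)$ is Jordan. But $\Diff(T^2\times\CP^2)$ is not Jordan
(Subsection \ref{heis}). Hence Theorem \ref{diff}.2 does not extend to two
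classes of degree one. The manifold $T^2\times S^2$ shows that the condition
on $b_1$ in Theorem \ref{diff}.3 cannot be dropped.
\item For odd $p$ the Heisenberg group of order $p^3$ acts on $\CP^{p-1}$
without fixed points, although the signature is $1$. Hence $\kappa_{p-1}$ has
to be divisible by $p$. The exponent of $d$ in Theorem \ref{orbit} is optimal
for $n=1$, see Subsection \ref{heis}.
\end{itemize}

\subsection{Open problems}

The following points are not settled here.
\begin{enumerate}
\item Question \ref{q1} remains open in general for manifolds which bound
rationally. Which torsion classes in $\Omega^{SO}_*$ contain a connected
manifold with non-Jordan diffeomorphism group?
\item We say nothing about the Lorentz case of Question \ref{q2}, and we do
not decide the complex and almost complex cases when all Chern numbers vanish.
\item Does Theorem \ref{diff} hold for homeomorphism groups?
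\item Can $d^{n+1}$ be replaced by $d^2$ in Theorem \ref{orbit}?
\end{enumerate}

\section{Surfaces}

\subsection{A secondary invariant in dimension one}

In this subsection we go through the classical case of surfaces. Here the
$\eta$-invariant reduces to a holonomy, and the whole argument is visible at
once.

\begin{lem}\label{surf}
Let $G$ act effectively on a closed connected oriented surface $X$, preserving
the orientation. Then the degree of an equivariant line bundle $L$ is an
integral linear combination of orbit lengths.
\end{lem}
\proof
Let $W$ be an invariant union of small discs around the points with
non-trivial stabilizer, and let $Z$ be the closure of $X\setminus W$. We choose
an invariant unitary connection on $L$ which is flat on $W$. The integral of
its Chern form over $Z/G$ equals $\deg(L)/|G|$. Up to sign and modulo $\Z$ this
integral is $\frac{1}{2\pi i}$ times the sum of the logarithms of the
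holonomies along the boundary circles of $Z/G$. The circle belonging to the
orbit of $x$ has a $|G_x|$-th root of unity as its holonomy. Hence
$\deg(L)/|G|\in\Z+\sum_x|G_x|^{-1}\Z$.
\hB

\subsection{Heisenberg groups}\label{heis}

In this subsection we recall the basic source of non-Jordan groups
\cite{Zar,CPS1,M2}. Let $r$ be an odd prime. We consider the following
transformations of $\R^2\times\C$:
$$a(x_1,x_2,w):=(x_1+\tfrac1r,\,x_2,\,e^{2\pi ix_2}w)\ ,\qquad
b(x_1,x_2,w):=(x_1,\,x_2+\tfrac1r,\,w)\ .$$
Their commutator multiplies $w$ by a primitive $r$-th root of unity. Hence
$a^r$ and $b^r$ commute with $a$ and $b$. The quotient of $\R^2\times\C$ by
$\langle a^r,b^r\rangle$ is a Hermitian line bundle $L_r$ of degree $\pm r$
over $T^2=\R^2/\Z^2$. On it, $a$ and $b$ generate a non-abelian group
$\Gamma_r$ of order $r^3$ which covers translations of $T^2$. Every abelian
subgroup of $\Gamma_r$ has index at least $r$.

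All orbits of $\Gamma_r$ in $T^2$ have length $r^2$, while
$\Sig(T^2,L_r)=\pm2r$. So Lemma \ref{surf} fails for actions with a kernel.
Such actions occur on fixed point sets, and we deal with them in Subsection
\ref{eff}.

Let $\cG$ be the group of transformations
\begin{equation}\label{gauge}
(x,k)\mapsto(x+t,\,h(x)k)\ ,\qquad t\in T^2\ ,\quad h\in C^\infty(T^2,SU(2))\ ,
\end{equation}
of $T^2\times SU(2)$. The $SU(2)$-bundle $L_r\oplus L_r^{-1}$ is trivial,
since $SU(2)$ is simply connected and the base has dimension two. A
trivialization yields an embedding
\begin{equation}\label{emb}
\Gamma_r\hookrightarrow\cG\ .
\end{equation}
If $SU(2)$ acts non-trivially on a manifold $Y$, then $\cG$ acts on
$T^2\times Y$ with kernel contained in $\{\pm1\}$. Since $\Gamma_r$ has odd
order, it acts effectively. Therefore $\Diff(T^2\times Y)$ is not Jordan.

\section{Invariants from the signature operator}

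\subsection{Characteristic numbers}

We first observe that twisted signatures capture all characteristic numbers.
Let $V$ be an equivariant complex vector bundle of rank $s$ with Chern roots
$y_1,\dots,y_s$. We put
\begin{equation}\label{gamma}
\gamma_iV:=\sum_{j=0}^i(-1)^{i-j}\binom{s-j}{i-j}\Lambda^jV\ .
\end{equation}
Then $\ch(\gamma_iV)$ is the $i$-th elementary symmetric function of
$e^{y_1}-1,\dots,e^{y_s}-1$. It equals $c_i(V)$ up to terms of higher degree.

\begin{lem}\label{numbers}
Let $X$ be a closed $G$-manifold of dimension $2n$. Let $c$ be a monomial of
degree $2n$ in the Chern classes of equivariant complex vector bundles of
constant rank. Then there is a $G$-bundle $E$ with
$\Sig(X,E)=2^n\langle c,[X]\rangle$.
\end{lem}
\proof
We take for $E$ the corresponding product of bundles (\ref{gamma}). Then
$\ch(E)=c$, and the constant term of $\cL(X)$ is $2^n$.
\hB

This applies to Pontrjagin classes, which up to sign are Chern classes of
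$TX\otimes\C$.

\subsection{$\eta$-invariants and $b^{an}$}\label{an}

Let $W$ be a $G$-manifold of dimension $2n\ge2$ such that $G$ acts freely on
$M:=\partial W$. Let $E$ be an equivariant vector bundle on $W$. All
constructions are additive in $E$ and therefore extend to $G$-bundles.

We choose an invariant Riemannian metric, and an invariant Hermitian metric
and connection on $E$, all of product form near $M$. Near $M$ the twisted
signature operator has the form $\sigma(\partial_u+A)$. Here $u$ is the inward
normal coordinate, $\sigma$ is a bundle isomorphism, and $A$ is a selfadjoint
elliptic operator on $M$. We write
$$\xi(A):=\tfrac12\big(\eta(A)+\dim\ker A\big)\ ,\qquad
\Omega:=\cL(\nabla^{TW})\wedge\ch(\nabla^E)\ .$$
With the spectral boundary condition the signature operator has an index $I$,
which is a virtual representation of $G$. The theorem of
Atiyah--Patodi--Singer \cite[I, Theorem 3.10]{APS} states that
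\begin{equation}\label{aps}
\dim I=\int_W\Omega-\xi(A)\ .
\end{equation}
Let $\bar A$ be the operator induced by $A$ on $M/G$.

\begin{ddd}
We define
$$b^{an}(W,E):=\left[\frac1{|G|}\int_W\Omega-\xi(\bar A)\right]\in\R/\Z\ .$$
\end{ddd}

By Theorem \ref{index} below this class does not depend on the geometric
choices.

\subsection{A geometric expression}

In this subsection we assume that $W$ can be closed up by a free action. So
let $X=W\cup_MZ$ be a closed $G$-manifold such that $G$ acts freely on $Z$, and
let $E$ be defined on all of $X$. We set
$$b^{geom}(X,E):=\left[\frac{\Sig(X,E)}{|G|}\right]\in\Q/\Z\ .$$

\begin{lem}\label{geom}
We have $b^{an}(W,E)=b^{geom}(X,E)$.
\end{lem}
\proof
We extend the geometry over $Z$ and apply (\ref{aps}) to the manifold $Z/G$.
Its boundary operator is conjugate to $-\bar A$, and
$\xi(-\bar A)\equiv-\xi(\bar A)$ modulo $\Z$. Hence
$|G|^{-1}\int_Z\Omega+\xi(\bar A)\in\Z$. Adding this integer to the
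representative of $b^{an}(W,E)$ gives
$|G|^{-1}\int_X\Omega=\Sig(X,E)/|G|$.
\hB

If $X$ is connected and of positive dimension and the action is effective,
then such a decomposition exists. Indeed, the fixed point set of every $g\ne1$
is a nowhere dense closed submanifold, and we can take for $Z$ any invariant
compact codimension zero submanifold of the free locus.

\section{The secondary index theorem}

\subsection{Construction of $b^{top}$}\label{top}

We keep the assumptions of Subsection \ref{an} and recall the fixed point
contributions from \cite[Section 6]{AS}. Let $1\ne g\in G$, and let $C(g)$ be
its centralizer. The fixed point set $F:=W^g$ is a closed submanifold of the
interior of $W$. Its normal bundle splits $C(g)$-equivariantly as
$$N=N_{-1}\oplus\bigoplus_{\mathrm{Im}\,\zeta>0}N_\zeta\ .$$
Here $N_{-1}$ is a real bundle on which $g$ acts by $-1$, and $N_\zeta$ is a
complex bundle on which $g$ acts by the root of unity $\zeta$. Since $g$
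preserves the orientation, $N_{-1}$ has even rank. So all components of $F$
have even dimension. We also have the eigenbundle decomposition
$E_{|F}=\bigoplus_\lambda E_\lambda$.

Let $\tilde F\to F$ be the orientation double cover. It is tautologically
oriented, and $C(g)$ preserves this orientation. Over $\tilde F$ the bundle
$N_{-1}$ inherits an invariant orientation. We write its Euler class as
$\prod_it_i$, where $\pm t_i$ are the Chern roots of $N_{-1}\otimes\C$. The
contribution of $F$ to the Lefschetz formula is
\begin{equation}\label{mu}
\mu_g:=\frac12\int_{\tilde F}\pm\,\cL(\tilde F)\,
\Big(\sum_\lambda\lambda\,\ch(E_\lambda)\Big)\,
\prod_i\tanh\frac{t_i}2\,
\prod_\zeta\prod_{y}\frac{\zeta e^{y}+1}{\zeta e^{y}-1}\ ,
\end{equation}
where $y$ runs over the Chern roots of $N_\zeta$. The sign records orientation
conventions. It is locally constant and $C(g)$-invariant, and it will play no
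role. The number $\mu_g$ depends only on the conjugacy class of $g$.

\begin{ddd}
We define
$$b^{top}(W,E):=\left[-\frac1{|G|}\sum_{g\ne1}\mu_g\right]\in\C/\Z\ .$$
\end{ddd}

\subsection{The index theorem}

\begin{theorem}\label{index}
We have $b^{an}(W,E)=b^{top}(W,E)$.
\end{theorem}
\proof
Let $\xi_g(A)$ be defined like $\xi(A)$, with the dimension of each eigenspace
replaced by the trace of $g$ on it. For $g\ne1$, Donnelly's equivariant form
of (\ref{aps}) \cite{Don} reads
$$\Tr(g|I)=\mu_g-\xi_g(A)\ .$$
We average these equations, together with (\ref{aps}), over $G$. The average
of the traces is the integer $\dim I^G$. The average of the $\xi_g(A)$ is the
$\xi$-invariant of the restriction of $A$ to invariant sections, and this
restriction is $\bar A$. Hence
$$\dim I^G=\frac1{|G|}\int_W\Omega-\xi(\bar A)
+\frac1{|G|}\sum_{g\ne1}\mu_g\ .$$
The assertion follows by reduction modulo $\Z$.
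\hB

\section{Calculations at $p$}

\subsection{The result}

In this section $G$ is a finite $p$-group. We let $v$ be the $p$-adic
valuation on the field generated by the roots of unity of $p$-power order,
normalized by $v(p)=1$. The letter $k$ denotes a non-negative integer. Recall
$\delta_p$ from (\ref{delta}).

\begin{prop}\label{closed}
Let $X$ be a closed $G$-manifold of dimension $2n$ with a $G$-bundle $E$ such
that $v(\Sig(X,E))\le k$. Then $X$ contains an orbit of length at most
$$p^{(n+1)k+\binom{n+1}2\delta_p(n)}\ .$$
\end{prop}

\begin{prop}\label{bdry}
Let $W$ and $E$ be as in Subsection \ref{an}, and assume that no $g\ne1$ fixes
a component of $W$ pointwise. Let $p^k<|G|$, and assume that the order of
$b^{an}(W,E)$ is finite and divisible by $|G|p^{-k}$. Then $W$ contains an
orbit of length at most
$$p^{nk+\binom{n+1}2\delta_p(n)}\ .$$
\end{prop}

If $E$ is the product of $W$ with a virtual representation of dimension zero,
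then $\Omega=0$, and $b^{an}(W,E)$ depends only on the boundary. In this case
Proposition \ref{bdry} deduces large stabilizers in every equivariant filling
from the spectrum on $M/G$ alone.

The two propositions are proved together in Subsection \ref{ind}. Let us first
note that they imply the theorem on orbits.

\medskip\noindent{\it Proof of Theorem \ref{orbit}.}\quad
For a $p$-group we apply Proposition \ref{closed} with $k=v(d)$ and use that
orbit lengths are powers of $p$. For an arbitrary finite group $G$ with Sylow
$p$-subgroup $P$, the $p$-part of $[G:G_x]$ divides $[P:P_x]$. So the assertion
follows by considering one prime at a time.
\hB

\subsection{Denominators}

In this subsection we show that the denominators in (\ref{mu}) are bounded in
terms of the dimension, however large the order of $g$ may be. We put
$\epsilon:=n/(p-1)$ for odd $p$, and $\epsilon:=2n+1$ for $p=2$. Thus
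$\lfloor\epsilon\rfloor=\delta_p(n)$.

\begin{lem}\label{den}
In the situation of Subsection \ref{top} assume that $\mu_g\ne0$. Then there
are a closed $C(g)$-manifold $Y$, which is a union of components of
$\tilde F$, and a $C(g)$-bundle $V$ on $Y$ such that
$$v(\Sig(Y,V))\le v(\mu_g)+\epsilon\ .$$
\end{lem}
\proof
Let $Y$ be the union of a $C(g)$-orbit of components of $\tilde F$. It
suffices to write the contribution of $Y$ to (\ref{mu}) as a finite sum of
terms $a\cdot\Sig(Y,V)$ with $v(a)\ge-\epsilon$. Let $2f$ be the dimension of
$Y$, let $2r$ be the rank of $N_{-1}$, and let $s$ be the sum of the complex
ranks of the $N_\zeta$. Then $f+r+s=n$, and $r=0$ if $p$ is odd.

We call a power series $\phi(w)=\sum_ja_jw^j$ {\em admissible} if
$v(a_j)\ge-(j+1)/(p-1)$ for all $j$. Let $U$ be an equivariant bundle of rank
$l$ with Chern roots $y_1,\dots,y_l$, and put $w_i:=e^{y_i}-1$. Every monomial
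symmetric function is an integral polynomial in the elementary ones. Hence, by
(\ref{gamma}), the part of $\prod_i\phi(w_i)$ of degree $j$ in the $w_i$ is a
sum of terms $a\cdot\ch(V)$. Here $V$ is a $C(g)$-bundle, $\ch(V)$ starts in
cohomological degree at least $2j$, and $v(a)\ge-(l+j)/(p-1)$.

A non-trivial root of unity $\zeta$ of $p$-power order satisfies
$v(\zeta-1)\le1/(p-1)$. Therefore, with $w=e^y-1$, the series
$$\frac{\zeta e^y+1}{\zeta e^y-1}
=\frac{\zeta+1+\zeta w}{\zeta-1}\,
\sum_{j\ge0}\Big(\frac{-\zeta w}{\zeta-1}\Big)^j$$
is admissible. For $p=2$ we also use
$$\prod_{i=1}^r\tanh\frac{t_i}2
=\prod_{i=1}^r\big(e^{t_i}-e^{-t_i}\big)\cdot\prod_{y}\frac1{2+(e^y-1)}\ ,$$
where $y$ runs over the $2r$ Chern roots of $N_{-1}\otimes\C$. The series
$1/(2+w)$ is admissible. Up to sign the first product on the right is
$\ch(\Lambda^+N_{-1}-\Lambda^-N_{-1})$, where $\Lambda^\pm$ are the two halves
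of the complexified exterior algebra defined by the Hodge star
\cite[Section 6]{AS}. These are $C(g)$-bundles. So are the $E_\lambda$, and
$v(\lambda)=0$.

We now multiply out (\ref{mu}). Terms of total degree $j>f$ vanish on $Y$. The
remaining coefficients have valuation at least
$$-v(2)-\frac{s+2r+f}{p-1}\ .$$
This is $-n/(p-1)$ for odd $p$, and it is at least $-2n-1$ for $p=2$.
\hB

\subsection{Transition to effective actions}\label{eff}

The kernel of an action may act non-trivially on a bundle, as in Subsection
\ref{heis}. In this subsection we remove it at the cost of passing to a
subgroup of controlled index. We use the following fact
\cite[Theorem 6.22]{Isa}: if $K$ is a normal subgroup of a finite $p$-group,
then every irreducible representation of the group is induced from a
representation $U_0$ of a subgroup $H\supseteq K$ such that $U_{0|K}$ is
irreducible.

\begin{lem}\label{untwist}
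Let $X$, $E$ and $k$ be as in Proposition \ref{closed}. Then there are a
subgroup $H\subseteq G$ of index at most $p^k$ and an $H$-invariant component
$X_0\subseteq X$ with the following property. If $\bar H$ denotes the image of
$H$ in $\Diff(X_0)$, then there is an $\bar H$-bundle $E_0$ on $X_0$ with
$v(\Sig(X_0,E_0))\le k$.
\end{lem}
\proof
Components in the same $G$-orbit contribute equally to $\Sig(X,E)$. Hence
there is a component $X_0$, with stabilizer $G_0$ of index $p^a$, such that
$v(\Sig(X_0,E))\le k-a$. Let $K\subseteq G_0$ be the kernel of the action on
$X_0$. Let $I$ be the index of the signature operator of $X_0$ twisted by $E$,
regarded as a virtual representation of $G_0$.

By Clifford's theorem the restriction to $K$ of an irreducible representation
of $G_0$ involves a single $G_0$-orbit $O$ of irreducible representations of
$K$, all with the same multiplicity. This gives a decomposition
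$I=\sum_OI_O$. We choose $O$ such that $v(\dim I_O)\le k-a$. Then some
irreducible constituent $U$ of $I_O$ satisfies $v(\dim U)\le k-a$. Since
$\dim U$ is a power of $p$, we have $\dim U\le p^{k-a}$.

We write $U$ as the representation induced from $U_0$, where
$K\subseteq H\subseteq G_0$ and $\rho:=U_{0|K}$ is irreducible. Then
$\rho\in O$ and $[G:H]\le p^a\dim U\le p^k$. Since $K$ acts trivially on
$X_0$, we can form
$$E_0:=\Hom_K(U_0,E_{|X_0})\ .$$
This is a bundle for the group $\bar H=H/K$. The group $K$ acts trivially on
differential forms, so that $\Sig(X_0,E_0)=\dim\Hom_K(\rho,I)$. Consequently
$$\dim I_O=|O|\cdot\dim\rho\cdot\Sig(X_0,E_0)\ ,$$
and $v(\Sig(X_0,E_0))\le k-a\le k$.
\hB

\subsection{The induction}\label{ind}

We now prove Propositions \ref{closed} and \ref{bdry} by induction on $n$.
For $n=0$ the component $X_0$ in Lemma \ref{untwist} is a point fixed by $H$,
and this gives Proposition \ref{closed}. Let $n\ge1$, and assume Proposition
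\ref{closed} in all dimensions less than $2n$. We abbreviate
$\delta:=\delta_p(n)$ and note that $\delta_p$ is non-decreasing.

We first show Proposition \ref{bdry}. By assumption every representative of
$b^{an}(W,E)$ is a rational number of valuation at most $k-v(|G|)$. Theorem
\ref{index} therefore gives
$$v\Big(\sum_{(g)\ne(1)}[G:C(g)]\,\mu_g\Big)\le k\ ,$$
where the sum runs over the non-trivial conjugacy classes. So there is an
element $g\ne1$ with $[G:C(g)]=p^c$ and $v(\mu_g)\le k-c$. Let $Y$ and $V$ be
given by Lemma \ref{den}. Since $\Sig(Y,V)$ is an integer, we have
$$0\le v(\Sig(Y,V))\le k-c+\delta\ .$$
The element $g$ fixes no component of $W$, so $\dim Y\le2(n-1)$. By induction
$Y$ contains a $C(g)$-orbit of length at most
$p^{n(k-c+\delta)+\binom n2\delta}$. Its image in $W$ lies in a $G$-orbit of
length at most $p^e$, where
$$e=c+n(k-c+\delta)+\binom n2\delta\le nk+\binom{n+1}2\delta\ .$$
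This proves Proposition \ref{bdry} in dimension $2n$.

We now show Proposition \ref{closed}. Let $H$, $X_0$ and $E_0$ be given by
Lemma \ref{untwist}. Since $[G:H]\le p^k$, it suffices to find an
$\bar H$-orbit in $X_0$ of length at most $p^{nk+\binom{n+1}2\delta}$. If
$|\bar H|\le p^k$, then any orbit will do. Otherwise we decompose
$X_0=W\cup_MZ$ with $\bar H$ acting freely on $Z$. By Lemma \ref{geom} we have
$$b^{an}(W,E_0)=\left[\frac{\Sig(X_0,E_0)}{|\bar H|}\right]\ ,$$
and the order of this class is divisible by $|\bar H|p^{-k}$. No non-trivial
element of $\bar H$ fixes a non-empty open subset of $X_0$. Hence Proposition
\ref{bdry} applies and provides the orbit.
\hB

\section{Application to the Jordan property}

\subsection{Reduction to $p$-groups}

In this section $X$ is a closed connected oriented manifold of dimension $m$.
We use the theorem of Csik\'os--Pyber--Szab\'o \cite[Theorem 1.4]{CPS2}: there
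is a constant depending only on $X$ such that every finite group acting
effectively on $X$ has a nilpotent subgroup of index at most this constant.
This is the only place where the classification of finite simple groups
enters.

We call a finite subgroup of $\Diff(X)$ {\em homologically trivial} if it acts
trivially on $H^*(X;\R)$. Such a group preserves the orientation.

\begin{lem}\label{red}
Let $\cD\subseteq\Diff(X)$ be a subgroup. Then $\cD$ is Jordan if there is a
constant $C$ such that one of the following conditions holds for all primes
$p$ and all homologically trivial $p$-subgroups $G\subseteq\cD$.
\begin{enumerate}
\item $G$ has an abelian subgroup of index at most $C$.
\item $G$ has an orbit of length at most $C$.
\end{enumerate}
\end{lem}
\proof
Since $X$ is connected, a stabilizer $G_x$ acts faithfully on $T_xX$. By
Jordan's theorem the second condition thus implies the first, with a larger
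constant. So assume the first.

Let $\beta_0$ be the sum of the Betti numbers of $X$. By Minkowski's lemma a
finite subgroup of $GL_{\beta_0}(\Z)$ injects into $GL_{\beta_0}(\F_3)$.
Together with \cite{CPS2} this shows that every finite subgroup of $\cD$ has a
homologically trivial nilpotent subgroup of bounded index. The latter is the
product of its Sylow subgroups. Each factor has an abelian subgroup of index
at most $C$, and this index is $1$ if $p>C$. The product of these abelian
subgroups has index at most $C^C$.
\hB

\subsection{Pontrjagin and Chern numbers}

\noindent{\it Proof of Theorems \ref{diff}.1 and \ref{symp}.1.}\quad
Let $m=2n$, and let $d_0\ne0$ be a Pontrjagin number of $X$. By Lemma
\ref{numbers} and Theorem \ref{orbit}, every homologically trivial $p$-group
has an orbit of length at most $\kappa_n|2^nd_0|^{n+1}$. Lemma \ref{red} shows
that $\Diff(X)$ is Jordan.

If the group preserves an almost complex structure, then $TX$ is an
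equivariant complex bundle, and the same argument applies to a Chern number. A
finite group of symplectomorphisms preserves a compatible almost complex
structure, and the Chern numbers do not depend on the choice of this
structure. This proves Theorem \ref{symp}.1.
\hB

\subsection{Classes of degree one}

\noindent{\it Proof of Theorem \ref{diff}.2.}\quad
Let $m=2n+1$ and $d_0:=\langle\alpha\cup p_I,[X]\rangle\ne0$. Let
$G\subseteq\Diff(X)$ be a homologically trivial $p$-group. In this proof
``bounded'' means bounded independently of $p$ and $G$.

We represent $\alpha$ by an invariant closed one-form and integrate it to a
smooth map $f:X\to\R/\Z$. Then $f(gx)=f(x)+\tau(g)$ for a homomorphism
$\tau:G\to\R/\Z$. Let $K:=\ker\tau$. A regular fibre $Y$ of $f$ is a closed
$K$-manifold. It is dual to $\alpha$ and has trivial normal bundle, so that
$\langle p_I,[Y]\rangle=\pm d_0$. We know nothing else about the topology of
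$Y$. But Lemma \ref{numbers} and Theorem \ref{orbit} give a point $x\in Y$
with
$$[K:K_x]\le\kappa_n|2^nd_0|^{n+1}\ .$$
By Jordan's theorem $K$ therefore has an abelian subgroup $A_0\subseteq K_x$
of index at most a bounded integer $R$.

The group $A_0$ embeds into $O(m)$ and is thus generated by at most $m$
elements. Hence $K$ is generated by at most $m+R$ elements, and the number of
homomorphisms from $K$ to the symmetric group $S_R$ is bounded. Let $A$ be the
intersection of their kernels. It has bounded index in $K$ and is contained in
$A_0$. It is characteristic in $K$ and therefore normal in $G$.

The fixed point set $X^A$ contains $x$. By Smith theory
\cite[III.4.1]{Bre} it has at most $\sum_i\dim H^i(X;\F_p)$ components, and
this number is bounded. Hence the set $\Sigma$ of characters of $A$ which
occur in $T_yX\otimes\C$ for some $y\in X^A$ has bounded cardinality. These
characters separate the elements of $A$, and $G$ permutes them. The kernel
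$G_1$ of the action of $G$ on $\Sigma$ thus has bounded index and centralizes
$A$.

We choose $g\in G_1$ such that $\tau(g)$ generates the cyclic group
$\tau(G_1)$. Then $\langle A,g\rangle$ is abelian, and its index in $G_1$ is at
most $[K:A]$. We conclude by Lemma \ref{red}.
\hB

\subsection{Classes of degree two}

\noindent{\it Proof of Theorem \ref{diff}.3.}\quad
Let $m=2n$, and let $t$ be the order of the finite group $H_1(X;\Z)$. Let $G$
be a homologically trivial $p$-group, and let $L$ be a Hermitian line bundle on
$X$. The average over $G$ of a curvature form of $L$ is cohomologous to that
form. So $L$ has a unitary connection with invariant curvature.

For $g\in G$ the bundle $g^*L\otimes L^{-1}$ is then flat, and its $t$-th power
has trivial holonomy. Hence the unitary connection preserving automorphisms of
$L^t$ which cover elements of $G$ form a central extension of $G$ by $U(1)$.
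The class of this extension in $H^2(G;U(1))$ is annihilated by $|G|$. It
therefore comes from the group of $|G|$-th roots of unity. So a finite
$p$-group which surjects onto $G$ acts on $L^t$.

We apply this to line bundles $L_i$ with $c_1(L_i)=x_i$ and form the fibre
product $\hat G$ over $G$ of the resulting groups. It is a finite $p$-group
with the same orbits in $X$ as $G$, and it acts on all the $L_i^t$. By Lemma
\ref{numbers} there is a $\hat G$-bundle $E$ with
$$\Sig(X,E)=\pm2^nt^l\langle x_1\cup\dots\cup x_l\cup p_I,[X]\rangle\ne0\ .$$
The absolute value of this number does not depend on $G$. We conclude by
Theorem \ref{orbit} and Lemma \ref{red}.
\hB

\section{Symplectic manifolds}

\subsection{Gauge transformations as symplectomorphisms}

The action of the group $\cG$ of (\ref{gauge}) on $T^2\times S^2$ does not
preserve a product symplectic form. In this subsection we correct the defect
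by adding two circles dual to the coordinates of $T^2$. The formula for the
correction comes from the minimal coupling construction of Sternberg and
Weinstein \cite{St,We}.

Let $SU(2)$ act on $S^2$ by rotations, and let $\omega_S$ be an invariant area
form. For $\xi\in\mathfrak{su}(2)$ let $\xi_S$ be the induced vector field. We
choose an equivariant moment map. It consists of functions $\nu_\xi$ on $S^2$,
linear in $\xi$, such that
$$d\nu_\xi=\omega_S(\xi_S,\cdot)\ ,\qquad
\nu_\xi(ks)=\nu_{k^{-1}\xi k}(s)\quad\mbox{for }k\in SU(2)\ .$$
Differentiating the second equation gives
$\omega_S(\xi_S,\xi'_S)=\nu_{[\xi,\xi']}$. On
$T^4\times S^2=T^2\times T^2\times S^2$, with coordinates $(x,y,s)$, we consider
the standard form
$$\omega:=dy_1\wedge dx_1+dy_2\wedge dx_2+\omega_S\ .$$
For $h\in C^\infty(T^2,SU(2))$ we put $\theta:=h^{-1}dh$ and
$\beta_i^h(x,s):=\nu_{\theta_x(\partial/\partial x_i)}(s)$. We define
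$$\Phi_h(x,y,s):=\big(x,\ y+(\beta_1^h(x,s),\beta_2^h(x,s)),\ h(x)s\big)\ .$$

\begin{prop}\label{lift}
The maps $\Phi_h$ and the translations in $x$ define a symplectic action of
$\cG$ on $(T^4\times S^2,\omega)$ with kernel $\{\pm1\}$.
\end{prop}
\proof
We have $(hk)^{-1}d(hk)=k^{-1}(h^{-1}dh)k+k^{-1}dk$. With the equivariance of
$\nu$ this gives
$$\beta_i^{hk}(x,s)=\beta_i^h(x,k(x)s)+\beta_i^k(x,s)\ ,$$
and hence $\Phi_{hk}=\Phi_h\circ\Phi_k$. Conjugating $\Phi_h$ by a translation
in $x$ has the effect of translating $h$. So we get an action of $\cG$. It
covers the action on $T^2\times S^2$, and its kernel is $\{\pm1\}$.

The translations preserve $\omega$. In order to treat $\Phi_h$ we set
$\beta:=\beta_1^hdx_1+\beta_2^hdx_2$. Then
\begin{equation}\label{first}
\Phi_h^*(dy_1\wedge dx_1+dy_2\wedge dx_2)
=dy_1\wedge dx_1+dy_2\wedge dx_2+d\beta\ .
\end{equation}
Let $u,u'$ be tangent to the first torus, and let $w,w'$ be tangent to $S^2$.
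The invariance of $\omega_S$ gives
$$\Phi_h^*\omega_S(u+w,u'+w')
=\omega_S\big(w+\theta(u)_S,\ w'+\theta(u')_S\big)\ .$$
On the other hand $d\beta(w,w')=0$. Using the Maurer--Cartan equation
$d\theta(u,u')=-[\theta(u),\theta(u')]$ we also get
\begin{align*}
d\beta(u,w)&=-d\nu_{\theta(u)}(w)=-\omega_S(\theta(u)_S,w)\ ,\\
d\beta(u,u')&=-\nu_{[\theta(u),\theta(u')]}
=-\omega_S(\theta(u)_S,\theta(u')_S)\ .
\end{align*}
Therefore $\Phi_h^*\omega_S=\omega_S-d\beta$. Adding (\ref{first}) we obtain
$\Phi_h^*\omega=\omega$.
\hB

\subsection{The counterexample}

\noindent{\it Proof of Theorem \ref{symp}.2.}\quad
By (\ref{emb}) and Proposition \ref{lift}, the group $\Gamma_r$ acts
symplectically on $(T^4\times S^2,\omega)$ for every odd prime $r$. The action
is effective since $\Gamma_r$ has odd order. The form $\omega$ does not depend
on $r$, and every abelian subgroup of $\Gamma_r$ has index at least $r$. Hence
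$\Symp(T^4\times S^2,\omega)$ is not Jordan. For $n>3$ we take the product with
the trivial action on $T^{2n-6}$.
\hB

\noindent{\it Proof of Corollary \ref{bord}.}\quad
A class in $\Omega^{SO}_*\otimes\Q$ is determined by its Pontrjagin numbers,
and a class in $\Omega^U_*$ by its Chern numbers. So Theorems \ref{diff}.1 and
\ref{symp}.1 exclude the non-zero classes. In the first case the zero class is
represented by $T^2\times S^{m-2}$, whose diffeomorphism group is not Jordan by
Subsection \ref{heis}. In the second case it is represented by
$T^{2n-2}\times S^2$, to which Theorem \ref{symp}.2 applies.
\hB

\begin{thebibliography}{CPS22}

\bibitem[APS]{APS} M.~F. Atiyah, V.~K. Patodi, I.~M. Singer,
{\em Spectral asymmetry and Riemannian geometry I, II},
Math. Proc. Cambridge Philos. Soc. 77 (1975), 43--69, and 78 (1975), 405--432.

\bibitem[AS]{AS} M.~F. Atiyah, I.~M. Singer,
{\em The index of elliptic operators III}, Ann. of Math. 87 (1968), 546--604.

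\bibitem[Bre]{Bre} G.~E. Bredon,
{\em Introduction to compact transformation groups}, Academic Press, 1972.

\bibitem[Bro]{Bro} W. Browder,
{\em Actions of elementary abelian $p$-groups}, Topology 27 (1988), 459--472.

\bibitem[BN]{BN} U. Bunke, N. Naumann,
{\em Secondary invariants for string bordism and topological modular forms},
Bull. Sci. Math. 138 (2014), 912--970, arXiv:0912.4875.

\bibitem[CF]{CF} P.~E. Conner, E.~E. Floyd,
{\em Differentiable periodic maps}, Springer, 1964.

\bibitem[CPS14]{CPS1} B. Csik\'os, L. Pyber, E. Szab\'o,
{\em Diffeomorphism groups of compact 4-manifolds are not always Jordan},
arXiv:1411.7524.

\bibitem[CPS22]{CPS2} B. Csik\'os, L. Pyber, E. Szab\'o,
{\em Finite subgroups of the homeomorphism group of a compact topological
manifold are almost nilpotent}, arXiv:2204.13375.

\bibitem[Don]{Don} H. Donnelly, {\em Eta invariants for $G$-spaces},
Indiana Univ. Math. J. 27 (1978), 889--918.

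\bibitem[Get]{Get} K. Gettig,
{\em On $p$-group actions and index divisibilities}, arXiv:2611.28449.

\bibitem[H19]{H1} O. Haution,
{\em Fixed point theorems involving numerical invariants},
Compos. Math. 155 (2019), 260--288.

\bibitem[H26]{H2} O. Haution,
{\em Essential $p$-dimension and Chern numbers}, arXiv:2608.08877.

\bibitem[Isa]{Isa} I.~M. Isaacs,
{\em Character theory of finite groups}, Academic Press, 1976.

\bibitem[Kaw]{Kaw} T. Kawasaki,
{\em The index of elliptic operators over $V$-manifolds},
Nagoya Math. J. 84 (1981), 135--157.

\bibitem[KZ]{KZ} J. Koll\'ar, Z. Zhuang,
{\em Essential dimension of isogenies}, arXiv:2402.15362.

\bibitem[M1]{M1} I. Mundet i Riera,
{\em Finite group actions on homology spheres and manifolds with nonzero Euler
characteristic}, arXiv:1403.0383.

\bibitem[M2]{M2} I. Mundet i Riera,
{\em Non Jordan groups of diffeomorphisms and actions of compact Lie groups on
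manifolds}, arXiv:1412.6964.

\bibitem[M3]{M3} I. Mundet i Riera, {\em Finite subgroups of Ham and Symp},
Math. Ann. 370 (2018), 331--380.

\bibitem[M4]{M4} I. Mundet i Riera,
{\em Jordan property for homeomorphism groups and almost fixed point property},
arXiv:2210.07081.

\bibitem[M5]{M5} I. Mundet i Riera,
{\em Actions of large finite groups on manifolds}, arXiv:2303.07784.

\bibitem[MS]{MS} I. Mundet i Riera, C. S\'aez-Calvo,
{\em Which finite groups act smoothly on a given 4-manifold?},
arXiv:1901.04223.

\bibitem[St]{St} S. Sternberg,
{\em Minimal coupling and the symplectic mechanics of a classical particle in
the presence of a Yang--Mills field},
Proc. Nat. Acad. Sci. USA 74 (1977), 5253--5254.

\bibitem[We]{We} A. Weinstein,
{\em A universal phase space for particles in Yang--Mills fields},
Lett. Math. Phys. 2 (1978), 417--420.

\bibitem[Zar]{Zar} Yu.~G. Zarhin,
{\em Theta groups and products of abelian and rational varieties},
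Proc. Edinb. Math. Soc. 57 (2014), 299--304.

\end{thebibliography}

\end{document}
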